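\documentclass[12pt]{amsart}
\usepackage{amssymb}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}

\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\newtheorem{conv}[thm]{Convention}
\newtheorem{nota}[thm]{Notation}
\newtheorem{rem}[thm]{Remark}
\newtheorem{rems}[thm]{Remarks}
\newtheorem{exa}[thm]{Example}
\newtheorem{sit}[thm]{}

\newcommand{\A}{{\mathbb A}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\D}{{\mathbb D}}
\newcommand{\F}{{\mathbb F}}
\newcommand{\PP}{{\mathbb P}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\cO}{{\mathcal O}}
\newcommand{\cL}{{\mathcal L}}
\newcommand{\cN}{{\mathcal N}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\GL}{\operatorname{GL}}
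\newcommand{\eps}{\varepsilon}

\title[Contractible affine varieties]{Contractible affine varieties\\ of positive Kodaira dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\thanks{{\it 2020 Mathematics Subject Classification}:
14R05, 14R10, 14E08, 14F45.\\
\mbox{\hspace{11pt}}{\it Key words}: contractible variety, homology plane,
exotic affine space, Kodaira dimension, uniruled variety}

\begin{document}

\begin{abstract}
By a theorem of Gurjar and Shastri, smooth contractible complex surfaces are
rational. We show that in higher dimensions a smooth contractible affine variety
need not even be uniruled: for every $n\ge 17$ there is one of dimension $n$ whose
smooth projective completions have Kodaira dimension $n-12$. The construction uses
a homology plane with an \'etale covering of general type.
\end{abstract}

\maketitle

{\footnotesize \tableofcontents}

\section*{Introduction}

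The rationality of completions of complex homology 2-cells was questioned by Van
de Ven \cite{VdV} and established by Gurjar and Shastri \cite{GuSh}; see
\cite{GuPrSh} for $\Q$-acyclic surfaces. The {\it Van de Ven problem} asks whether
smooth contractible varieties of any dimension are rational. It is stated as open
in \cite[\S 2.1]{Za2}, in \cite[Question 8]{AsOs} and recently in \cite{LiRo},
where the Koras-Russell threefolds are shown to be rational.

It has been known since Ramanujam's example \cite{Ra} that a contractible variety
$X$ can have maximal {\it logarithmic} Kodaira dimension. The restrictions on a
smooth projective completion $\bar X$ are more severe: it is simply connected and
carries no holomorphic forms of positive degree (see e.g., \cite[\S 2]{LiRo}). Here
we show that $\bar X$ can nevertheless have many pluricanonical forms. Our result is
that {\em for every $n\ge 17$ there is a smooth contractible affine variety $X$ of
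dimension $n$ over $\C$ with $\kappa(\bar X)=n-12$}; cf.\ Theorem \ref{main}. Thus
$X$ is an exotic affine space which is not covered by rational curves, complete or
not. In particular the Van de Ven problem has a negative answer, and this remains so
if ``rational'' is weakened to ``uniruled'' or to ``of non-positive Kodaira
dimension'' (Corollary \ref{exotic}).

The variety $X$ is assembled from

\smallskip

\noindent {\it a homology plane} $F$ with an \'etale Galois covering which is
birational to a product of two curves of genus $\ge 2$,

\smallskip

\noindent {\it a representation} $V$ of the Galois group $A$ of this covering,
together with an invariant polynomial $f$ such that the twisted cohomology of
$\{f\ne 0\}$ is one-dimensional, and

\smallskip

\noindent {\it a contractible surface} $Z$ of tom Dieck and Petrie, fibered over
the affine line.

\smallskip

The group $A$ is perfect, and so acts trivially on every one-dimensional vector
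space. For this reason the covering of $F$ is invisible in the homology of $X$,
although it contributes to the plurigenera.

Section 1 contains the facts on fibrations that we need. In section 2 we construct
$F$ by the method of cutting cycles of tom Dieck and Petrie \cite{tDPe2}. The
underlying arrangement of six lines was used by Zaidenberg \cite{Za1} to produce
contractible surfaces, and by Aguilar Aguilar \cite{Ag} to produce homology planes
whose fundamental groups map onto infinite orbicurve groups. We then let $F$
degenerate to an affine plane located at infinity, in such a way that the covering
undergoes a quadratic twist and yet stays unramified (Proposition \ref{degen}). This
twist supplies pluricanonical forms in the direction of the parameter space.

In section 3 we obtain an affine variety with the homology of a circle, and in
section 4 we make it contractible by adding one fiber. As in the cyclic covering
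constructions of contractible hypersurfaces (see \cite{Ka}), the unwanted homology
is killed by a monodromy without eigenvalue $1$. The Kodaira dimension is computed
in section 5.

We do not know whether a contractible variety can be of general type, and our method
gives nothing in dimensions $3\le n\le 16$.

\section{Generalities on fibrations}

\begin{conv}
Varieties are defined over $\C$, and topological notions refer to the classical
topology. A variety is {\it acyclic} if it has the integral homology of a point. A
{\it homology plane} is a smooth acyclic surface. By $\kappa(Y)$ we always mean the
Kodaira dimension of a smooth projective model of $Y$.

We let $\Lambda$ be an algebraically closed field of arbitrary characteristic. For
$\lambda\in\Lambda^\times$ we denote by $\cL_\lambda$ the local system of rank one
on $\C^*$ with monodromy $\lambda$. For invertible functions $g,h$ we have
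$(gh)^*\cL_\lambda\cong g^*\cL_\lambda\otimes h^*\cL_\lambda$. Moreover
$H^*_c(\C^*,\cL_\lambda)=0$ if $\lambda\ne 1$.
\end{conv}

\begin{lem}\label{fib}
Let $\pi:Y\to Y'$ be a smooth surjective morphism of smooth varieties with
connected fibers of dimension $d$.

{\em (a)} We have $R^{2d}\pi_!\Lambda\cong\Lambda$. If all fibers are acyclic then
$H^{i+2d}_c(Y,\pi^*\cL)\cong H^i_c(Y',\cL)$ for every local system $\cL$ of
$\Lambda$-vector spaces on $Y'$.

{\em (b)} For a general fiber $Y_y$ the sequence
$\pi_1(Y_y)\to\pi_1(Y)\to\pi_1(Y')\to 1$ is exact.
\end{lem}

\begin{proof}
The stalks of $R^i\pi_!\Lambda$ are the groups $H_c^i(Y_y,\Lambda)$. Hence the trace
map $R^{2d}\pi_!\Lambda\to\Lambda$ is an isomorphism, and for acyclic fibers the other
direct images vanish by Poincar\'e duality. Now (a) follows from the projection
formula. Part (b) is a special case of \cite[Lemma 1.5]{No}.
\end{proof}

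\begin{defi}
Let $Y\to\C^*=\Spec\C[s,s^{-1}]$ be a morphism with $Y$ affine. An {\it arc} of $Y$
is a holomorphic section $\gamma$ over a punctured disc around $s=0$ along which
every regular function on $Y$ has at most a pole at $s=0$. The {\it loop of
$\gamma$} is its restriction to a small circle $|s|={\rm const}$.
\end{defi}

The next lemma is a form of N\'eron's smoothening \cite[Ch.\ 3]{BLR}; see also
\cite{KaZa} for affine modifications. We give the proof because our arcs go to
infinity.

\begin{lem}\label{fill}
Let $Y\to\C^*$ be a smooth morphism of relative dimension $d$, where $Y$ is an
irreducible affine variety, and let $\gamma$ be an arc of $Y$. Then $Y\to \C^*$
extends to a smooth morphism $Y^+\to\A^1$, with $Y^+$ affine and irreducible, such
that the fiber $Y^+\setminus Y$ over $0$ is isomorphic to $\A^d$ and $\gamma$ extends
to a holomorphic section over the full disc. In particular, the loop of $\gamma$ is a
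meridian of the divisor $Y^+\setminus Y$.
\end{lem}

\begin{proof}
Embed $Y$ as a closed subvariety of $\A^{d+r}\times\C^*$, with ideal $I$. Let
$\cO=\C\{s\}$ and $K=\cO[s^{-1}]$, so that $\gamma\in K^{d+r}$. Since $Y$ is smooth
over $\C^*$, there are $g_1,\ldots,g_r\in I\cdot K[y]$ with
$$
g_i(\gamma+y)=\ell_i(y)+\sum_{j\ge 2}g_{ij}(y)\,,
$$
where $g_{ij}$ is homogeneous of degree $j$ and the linear forms $\ell_i$ are
independent over $K$. Passing to $K$-linear combinations we may assume that the
$\ell_i$ have coefficients in $\cO$ and are independent modulo $s$. Choose $m\ge 1$
such that all $s^{m-1}g_{ij}$ have coefficients in $\cO$. Write
$\gamma=\gamma'+s^m\gamma''$, where the entries of $\gamma'$ are Laurent polynomials
and those of $\gamma''$ lie in $s\cO$.

We take $y'=(y-\gamma')/s^m$ as new coordinates on $\A^{d+r}\times\C^*$, and let $Y^+$
be the closure of $Y$ in the corresponding space $\A^{d+r}\times\A^1$. It is flat over
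$\A^1$, and $\gamma$ becomes the section $y'=\gamma''$, which is holomorphic at $s=0$.
The polynomials
$$
s^{-m}g_i=\ell_i(y'-\gamma'')+\sum_{j\ge 2}s^{(j-1)m}g_{ij}(y'-\gamma'')\in\cO[y']
$$
vanish on $Y^+\times_{\A^1}\Spec\cO$, as this scheme has no $s$-torsion. Modulo $s$
they reduce to $\ell_i(y')$. Thus the fiber of $Y^+$ over $0$ is a closed subscheme of
a linear subspace $\A^d$. It contains the point $y'=0$, so it has dimension $d$ and
coincides with $\A^d$ as a scheme. Being flat with smooth fibers, $Y^+\to\A^1$ is
smooth.
\end{proof}

\begin{exa}\label{tdp}
Consider the surface
$$
Z=\left\{(c,u,v)\in\A^3\,\Big|\,\frac{(1+cu)^9-(1+cv)^7}{c}=1\right\}
$$
and the projection $q:Z\to\A^1$, $q(c,u,v)=c$. By \cite[Theorem A]{tDPe1} $Z$ is
contractible. The fiber over $0$ is the line $9u-7v=1$. Letting $y=1+cu$ and $z=1+cv$,
the fiber over $c\ne 0$ is the curve $y^9-z^7=c$. Thus $q$ is smooth with connected
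fibers, and over $\C^*$ it is the Milnor fibration of $y^9-z^7$. We note two
consequences.

(1) For every disc $\D$ centered at $0$ the inclusion $q^{-1}(\D)\subseteq Z$ is a
homotopy equivalence. So $q^{-1}(\D)$ is simply connected.

(2) The sheaf $R^1q_!\Lambda$ is the extension by zero of a local system $\cN$ on
$\C^*$. The monodromy of $\cN$ has characteristic polynomial
$$
\frac{(\lambda^{63}-1)(\lambda-1)}{(\lambda^9-1)(\lambda^7-1)}\in\Z[\lambda]
$$
(see \cite[\S 9]{Mi}), whose value at $\lambda=1$ is $1$. Hence, whatever the
characteristic of $\Lambda$, the local system $\cN$ is an iterated extension of local
systems $\cL_\lambda$ with $\lambda\ne 1$.
\end{exa}

\section{A homology plane and its covering}

\begin{sit}\label{groups}
The group $A_1=\SL_2(\F_7)$ is generated by
$$
g_1=\begin{pmatrix}0&1\\-1&0\end{pmatrix},\qquad
g_2=\begin{pmatrix}1&1\\0&1\end{pmatrix},\qquad g_3=(g_1g_2)^{-1}\,,
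$$
which have orders $4$, $7$, $3$, respectively. Its only non-trivial proper normal
subgroup is the center, generated by $\eps:=g_1^2=-1$. Let $V_1$ be the space of
functions $\psi:\F_7^2\setminus\{0\}\to\C$ with $\psi(ap)=\left(\frac a7\right)\psi(p)$
for all $a\in\F_7^\times$. It has dimension $8$, and $A_1$ acts by signed permutations
on a basis indexed by $\PP^1(\F_7)$. This action is faithful, since $\eps$ acts as
$\left(\frac{-1}7\right)=-1$.

Let further $V_2=\C^5$ with basis $e_1,\ldots,e_5$, and let $A_2\subseteq\GL(V_2)$ be
generated by the signed permutations
$$
h_1:e_i\mapsto e_{i+1}\quad (i\in\Z/5),\qquad
h_2:(e_1,e_2,e_3,e_4,e_5)\mapsto(-e_4,e_1,e_3,-e_2,e_5)\,.
$$
The product $h_1h_2$ sends $(e_1,\ldots,e_5)$ to $(-e_5,e_2,e_4,-e_3,e_1)$. So $h_1$,
$h_2$ and $h_3:=(h_1h_2)^{-1}$ have orders $5$, $3$, $4$, respectively.

Each of the groups $A_1,A_2$ is generated by three elements of pairwise coprime orders
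with product $1$, and so is perfect. Therefore $A:=A_1\times A_2$ is perfect. It acts
faithfully on $V:=V_1\oplus V_2\cong\A^{13}$ by signed permutations of the coordinates
$x_1,\ldots,x_{13}$. This action has determinant $1$ and preserves the polynomial
$$
f=\prod_{i=1}^{13}(1-x_i^2)\,.
$$
\end{sit}

\begin{lem}\label{beta}
Let $V^*=\{f\ne0\}\subseteq V$ and $\lambda\ne1$. Then $H^i_c(V^*,f^*\cL_\lambda)$
vanishes for $i\ne13$ and is one-dimensional for $i=13$. The group $A$ acts trivially
on it.
\end{lem}

\begin{proof}
The local system $(1-x^2)^*\cL_\lambda$ on $\A^1\setminus\{\pm1\}$ is non-trivial of
rank one, so its groups $H^0_c$ and $H^2_c$ vanish. As the Euler characteristic is $-1$,
the group $H^1_c$ is one-dimensional; this is the cohomological form of Euler's beta
integral. The first assertion now follows from the K\"unneth formula, and the second
from the fact that $A$ is perfect.
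\end{proof}

\begin{sit}\label{plane}
Let $\xi,\eta$ be the coordinates on $\PP^1\times\PP^1$, let
$(c_1,c_2,c_3)=(0,1,\infty)$, and consider
$$
U=(\PP^1\setminus\{c_1,c_2,c_3\})\times(\PP^1\setminus\{c_1,c_2,c_3\})\,.
$$
We have $\pi_1(U)=\Pi_1\times\Pi_2$, where $\Pi_1$ is generated by positive loops
$\alpha_i$ around $\xi=c_i$ with $\alpha_1\alpha_2\alpha_3=1$, and $\Pi_2$ by similar
loops $\beta_j$ around $\eta=c_j$.

Given a node $(c_i,c_j)$ of the boundary, with local coordinates $\xi',\eta'$, and
coprime integers $a,b\ge2$, we resolve the indeterminacy of $\xi'^b/\eta'^a$ by
blowups. We add to $U$ the last exceptional curve, minus its two points of intersection
with the rest of the boundary. Near the added curve $E\cong\C^*$ there are coordinates
$(x,y)\in\A^1\times\C^*$ with
$$
E=\{x=0\},\qquad \xi'=x^ay^{a'},\qquad \eta'=x^by^{b'},\qquad ab'-ba'=1\,.
$$
Hence $\alpha_i^a\beta_j^b$ is a meridian of $E$, and the tube over a generator of
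$H_1(E)$ has class $\pm\alpha_i\otimes\beta_j\in H_2(U)$.

We perform this operation at four nodes, with the data
$$
\begin{array}{c|cccc}
(i,j)&(1,1)&(2,2)&(3,3)&(1,2)\\ \hline
(a,b)&(8,5)&(7,51)&(3,4)&(4,21)
\end{array}
$$
The result is a smooth quasi-projective surface $F=U\cup E_1\cup\ldots\cup E_4$.

Finally, let $C_1\to\PP^1$ and $C_2\to\PP^1$ be the Galois coverings with groups $A_1$
and $A_2$, branched over $c_1,c_2,c_3$, with monodromy $\alpha_i\mapsto g_i$ and
$\beta_j\mapsto h_j$, respectively.
\end{sit}

\begin{prop}\label{hplane}
{\em (a)} $F$ is an affine homology plane.

{\em (b)} The surjection $\pi_1(U)\to A$, $\alpha_i\mapsto g_i$, $\beta_j\mapsto h_j$,
factors through a homomorphism $\varrho:\pi_1(F)\to A$. The corresponding \'etale
covering $\tilde F\to F$ is $A$-equivariantly birational to $C_1\times C_2$.
\end{prop}

\begin{proof}
(a) Since $H_3(U)=0$, the sequence of the pair $(F,U)$ reads
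\begin{multline*}
0\to H_3(F)\to\bigoplus_\nu H_1(E_\nu)\stackrel{\partial_2}{\longrightarrow}H_2(U)\to
H_2(F)\\
\to\bigoplus_\nu H_0(E_\nu)\stackrel{\partial_1}{\longrightarrow}H_1(U)\to H_1(F)\to0\,.
\end{multline*}
The group $H_2(U)$ is free with basis $\alpha_i\otimes\beta_j$, $1\le i,j\le2$. Up to
sign, $\partial_2$ maps the generators to
$$
\alpha_1\otimes\beta_1,\quad\alpha_2\otimes\beta_2,\quad
(\alpha_1+\alpha_2)\otimes(\beta_1+\beta_2),\quad\alpha_1\otimes\beta_2\,,
$$
and so is an isomorphism. In the basis $\alpha_1,\alpha_2,\beta_1,\beta_2$ of $H_1(U)$
the map $\partial_1$ has determinant
$$
\begin{vmatrix}8&0&5&0\\0&7&0&51\\-3&-3&-4&-4\\4&0&0&21\end{vmatrix}
=5\cdot941-4\cdot1176=1\,.
$$
Thus $F$ is acyclic. By Fujita's lemma (\cite{Fu}; see \cite[Lemma 2.1]{Za2}) a smooth
acyclic quasi-projective surface is affine.

(b) The kernel of $\pi_1(U)\to\pi_1(F)$ is normally generated by the four meridians.
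Their images $g_1^8h_1^5$, $g_2^7h_2^{51}$, $g_3^3h_3^4$ and $g_1^4h_2^{21}$ in $A$ are
trivial by \ref{groups}. Over $U$ the coverings $\tilde F$ and $C_1\times C_2$ coincide.
\end{proof}

Let $\iota$ act on $\tilde F\times\C^*$ by $(p,\rho)\mapsto(\eps p,-\rho)$. Since $\eps$
is central in $A$, the map
\begin{equation}\label{twist}
(\tilde F\times\C^*)/\iota\longrightarrow F\times\C^*,\qquad s=\rho^2\,,
\end{equation}
is an \'etale Galois covering with group $A$. It would be ramified along $s=0$ if we
completed the base to $F\times\A^1$. A different choice of the special fiber avoids
this.

\begin{prop}\label{degen}
The projection $F\times\C^*\to\C^*$ extends to a smooth morphism $M\to\A^1$, with $M$
affine and with fiber $\A^2$ over $0$, such that {\em (\ref{twist})} extends to an
\'etale Galois covering $\tilde M\to M$ with group $A$.
\end{prop}

\begin{proof}
Apply Lemma \ref{fill} to the arc $\xi=s^2$, $\eta=2$ of $F\times\C^*$. The covering
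(\ref{twist}) corresponds to the homomorphism
$$
\pi_1(F)\times\Z\to A,\qquad(\alpha,j)\mapsto\varrho(\alpha)\eps^j\,.
$$
The loop of our arc is conjugate to $(\alpha_1^2,1)$, which is mapped to $g_1^2\eps=1$.
As this loop is a meridian of the special fiber, the homomorphism factors through
$\pi_1(M)$. The resulting finite covering of $M$ is algebraic by Riemann's existence
theorem.
\end{proof}

\section{A homology circle}

\begin{nota}\label{tower}
We fix $n\ge17$ and let $k=n-16$,
$$
T=\{t\in\A^k\mid t_1\ne0\}\qquad\text{and}\qquad P=t_1^{2k+8}+\ldots+t_k^{2k+8}-1\,.
$$
Let $B=T\times_{\A^1}M$ be the pullback of $M$ under $P:T\to\A^1$, and let
$\tilde B\to B$ be the pullback of $\tilde M\to M$. The morphism $B\to T$ is smooth. Its
fibers are isomorphic to $F$ or to $\A^2$, and so are acyclic.

The quotient $W=(\tilde B\times V)/A$ is a vector bundle of rank $13$ over $B$. The
invariant $f$ descends to a regular function on $W$, equal to $1$ on the zero section.
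We let $\varphi=t_1f$ and
$$
X^*=W\times_{\A^1}Z=
\left\{(p,u,v)\in W\times\A^2\,\Big|\,
\frac{(1+\varphi(p)u)^9-(1+\varphi(p)v)^7}{\varphi(p)}=1\right\},
$$
where the fiber product is taken with respect to $\varphi$ and $q$. Thus we have a tower
of affine varieties
\begin{equation}\label{tow}
X^*\stackrel{r}{\longrightarrow}W\longrightarrow B\longrightarrow T
\stackrel{t_1}{\longrightarrow}\C^*\,,
\end{equation}
in which all morphisms are smooth and surjective with connected fibers. In particular
$X^*$ is smooth and irreducible, of dimension $1+13+2+k=n$.
\end{nota}

\begin{prop}\label{circle}
$X^*$ has the integral homology of a circle.
\end{prop}

\begin{proof}
Let $W^*=\{\varphi\ne0\}=\{f\ne0\}\subseteq W$. We first show that
\begin{equation}\label{van}
H^*_c(W^*,\varphi^*\cL_\lambda)=0\qquad\text{for}\quad\lambda\ne1\,.
\end{equation}
The projection $\pi:W^*\to B$ is the fiber bundle with fiber $V^*$ associated to the
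covering $\tilde B\to B$. So $R^i\pi_!(f^*\cL_\lambda)$ is the local system associated to
the $A$-module $H^i_c(V^*,f^*\cL_\lambda)$. By Lemma \ref{beta} it is zero for $i\ne13$,
and constant of rank one for $i=13$. Using the projection formula and Lemma \ref{fib}(a)
we obtain
$$
H^{i}_c(W^*,\varphi^*\cL_\lambda)\cong H^{i-13}_c(B,t_1^*\cL_\lambda)\cong
H^{i-17}_c(T,t_1^*\cL_\lambda)\,.
$$
The last group vanishes since $T=\C^*\times\A^{k-1}$. This proves (\ref{van}).

By base change and Example \ref{tdp}(2), $R^1r_!\Lambda$ is the extension by zero of the
local system $\varphi^*\cN$ on $W^*$, and (\ref{van}) gives $H^*_c(W,R^1r_!\Lambda)=0$.
The only other non-zero direct image is $R^2r_!\Lambda\cong\Lambda$. Applying Lemma
\ref{fib}(a) to the remaining morphisms in (\ref{tow}) yields
$$
H^{i}_c(X^*,\Lambda)\cong H^{i-2}_c(W,\Lambda)\cong H^{i-2n+2}_c(\C^*,\Lambda)\,.
$$
By Poincar\'e duality $X^*$ has the Betti numbers of a circle over every $\Lambda$. Its
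integral homology being finitely generated, the result follows from the universal
coefficient theorem.
\end{proof}

\begin{lem}\label{pione}
The projection $X^*\to B$ induces an isomorphism of fundamental groups.
\end{lem}

\begin{proof}
As $W\to B$ is a vector bundle, it suffices to treat $r$. By Lemma \ref{fib}(b) we must
show that the fundamental group of a general fiber of $r$ has trivial image in
$\pi_1(X^*)$. Over the connected set $W^*$ the map $r$ is a fiber bundle, so we may use
any fiber over $W^*$. The zero divisor of $\varphi$ is non-empty and reduced. Hence there
is a holomorphic disc $\D\subseteq W$, centered on this divisor, on which $\varphi$ is a
coordinate. Then $r^{-1}(\D)\cong q^{-1}(\D)$ contains fibers over $W^*$ and is simply
connected by Example \ref{tdp}(1).
\end{proof}

\section{The contractible variety}

\begin{sit}\label{defX}
Let $T^\circ=\{P\ne0\}\subseteq T$. Then $U\times T^\circ$ is a dense open subset of $B$.
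We define an arc $\gamma$ of $t_1:X^*\to\C^*$ as follows. Its projection to $B$ is the
arc
$$
\xi=s,\qquad\eta=s,\qquad t=(s,0,\ldots,0)
$$
in $U\times T^\circ$. We lift this to the zero section of $W$, so that $\varphi=s$, and
then to $X^*$ by
$$
u=\frac{(1+s)^{1/9}-1}{s}\in\C\{s\},\qquad v=0\,.
$$
Let $X$ be the smooth affine variety obtained by applying Lemma \ref{fill} to $X^*$ and
$\gamma$. Thus $\dim X=n$ and $X\setminus X^*\cong\A^{n-1}$.
\end{sit}

\begin{thm}\label{contr}
$X$ is contractible.
\end{thm}

\begin{proof}
By the Thom isomorphism, $H_i(X,X^*)\cong H_{i-2}(\A^{n-1})$ is zero for $i\ne2$, and the
boundary map sends a generator of $H_2(X,X^*)\cong\Z$ to the loop of $\gamma$. The
function $t_1$ has winding number $1$ on this loop. So the loop generates
$H_1(X^*)\cong\Z$, and Proposition \ref{circle} shows that $X$ is acyclic. By the theorems
of Hurewicz and Whitehead it remains to check that $\pi_1(X)$ is abelian.

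Using Lemma \ref{pione} we get a surjection
$$
\theta:\Pi_1\times\Pi_2\times\pi_1(T^\circ)\longrightarrow\pi_1(B)\cong\pi_1(X^*)
\longrightarrow\pi_1(X)\,.
$$
The loop of $\gamma$ bounds a disc in $X$, and its projection to $U\times T^\circ$ is
conjugate to $(\alpha_1,\beta_1,\mu)$ for some $\mu\in\pi_1(T^\circ)$. Hence
$$
\theta(\alpha_1)\,\theta(\beta_1)\,\theta(\mu)=1\,.
$$
Since $\beta_1$ and $\mu$ commute with $\Pi_1$, the element $\theta(\alpha_1)$ commutes
with $\theta(\alpha_2)$. As $\alpha_1,\alpha_2$ generate $\Pi_1$, the group
$\theta(\Pi_1)$ is abelian. It also commutes with the images of the two other factors, and
so is central in $\pi_1(X)$. For the same reason $\theta(\Pi_2)$ is central.

The group $\Pi_1\times\Pi_2$ maps onto the fundamental group of the general fiber $F$ of
$B\to T$. By Lemma \ref{fib}(b), $\pi_1(X)/\theta(\Pi_1\times\Pi_2)$ is therefore a
quotient of $\pi_1(T)\cong\Z$. A group with a cyclic quotient by a central subgroup is
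abelian.
\end{proof}

\section{The Kodaira dimension}

We first represent $X$ birationally as a quotient of a product.

\begin{nota}\label{prod}
Let
$$
Y=\{(x,y,z)\in V\times\A^2\mid y^9-z^7=f(x)\}\,.
$$
Let $S$ be the smooth double cover of $\PP^k$ with affine equation $\rho^2=P(t)$, and let
$\tilde S$ be a variety with function field $\C(S)(\tau)$, where $\tau^{63}=t_1$. The group
$$
\Gamma=A\times\langle\iota\rangle\times\mu_{63},\qquad\iota^2=1\,,
$$
acts birationally on each of $Y$, $C_1$, $C_2$, $\tilde S$ as follows.
\begin{enumerate}
\item[(i)] $A$ acts on $Y$ via $V$, on $C_i$ via $A_i$, and trivially on $\tilde S$.
\item[(ii)] $\iota$ acts on $C_1$ as $\eps$, on $\tilde S$ by $\rho\mapsto-\rho$, and
trivially on $Y$ and $C_2$.
\item[(iii)] $\zeta\in\mu_{63}$ acts by $\tau\mapsto\zeta\tau$, $y\mapsto\zeta^{-7}y$,
$z\mapsto\zeta^{-9}z$, fixes $x$, $t$, $\rho$, and acts trivially on $C_1$ and $C_2$.
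\end{enumerate}
The action on the product is faithful.
\end{nota}

\begin{lem}\label{bir}
$X$ is birational to $(Y\times C_1\times C_2\times\tilde S)/\Gamma$.
\end{lem}

\begin{proof}
The functions $y'=\tau^7y$ and $z'=\tau^9z$ satisfy $y'^9-z'^7=t_1f$. They are invariant
under $\Gamma$, and $\C(Y\times\tilde S)=\C(S)(x,y',z')(\tau)$. Hence the quotient of the
product by $\mu_{63}$ is birational to the hypersurface $y'^9-z'^7=t_1f$ in
$V\times C_1\times C_2\times S\times\A^2$. By Proposition \ref{hplane}(b) and
(\ref{twist}), $W$ is birational to
$(V\times C_1\times C_2\times S)/(A\times\langle\iota\rangle)$. Finally, over $W^*$ the
variety $X^*$ is given by $y'^9-z'^7=\varphi$, see Example \ref{tdp}.
\end{proof}

\begin{sit}\label{delta}
By an {\it $N$-canonical form} on a variety we mean a non-zero rational section $\Omega$
of the $N$-th power of the canonical sheaf. For a divisorial valuation $v$ of the function
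field, normalized to have value group $\Z$, we let
$$
\delta_\Omega(v)=1+\frac{\ord_v\Omega}{N}\,.
$$
We call $\Omega$ {\it regular} if it is so on a smooth projective model or, equivalently,
if $\delta_\Omega(v)\ge1$ for all $v$. The restriction of $v$ to a subfield containing $\C$
is either trivial or of the form $l\cdot w$, with $w$ divisorial and $l\ge1$; this follows
from Abhyankar's inequality (cf.\ \cite[Lemma 2.45]{KoMo}). If the field extension is
finite and $\Omega$ is defined over the subfield, then by the ramification formula
\begin{equation}\label{hur}
\delta_\Omega(v)=l\cdot\delta_\Omega(w)\,.
\end{equation}
For $N=1$ the number $\delta_\Omega(w)$ is an integer. So a canonical form is regular as
soon as its pullback under a generically finite dominant map is regular.

We say that an automorphism $\sigma$ {\it fixes} $v$ if it preserves $v$ and acts trivially
on its residue field.
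\end{sit}

The following descent criterion is a variant of the Reid-Tai criterion \cite{Re, Ta}.

\begin{lem}\label{desc}
Let a finite group $\Gamma$ act birationally on varieties $Y_1,\ldots,Y_m$, faithfully on
their product. Let $\Omega_i$ be a regular $\Gamma$-invariant $N$-canonical form on $Y_i$.
Assume that for every $\sigma\in\Gamma\setminus\{1\}$ there is an index $i$ such that

\medskip

\noindent $(*)$\quad $\sigma$ acts on $Y_i$ with order $e_i>1$, and
$\delta_{\Omega_i}(w)\ge e_i$ for every divisorial valuation $w$ of $\C(Y_i)$ fixed by
$\sigma$.

\medskip

\noindent Then $\Omega=\Omega_1\boxtimes\ldots\boxtimes\Omega_m$ descends to a regular form
on $(Y_1\times\ldots\times Y_m)/\Gamma$.
\end{lem}

\begin{proof}
Let $v$ be a divisorial valuation of the product. The elements of $\Gamma$ that fix $v$
form a cyclic group $\langle\sigma\rangle$, whose order $e$ is the ramification index of $v$
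over the quotient. By (\ref{hur}) we have to show that $\delta_\Omega(v)\ge e$. This is
clear if $e=1$. Otherwise choose $i$ as in $(*)$.

The restriction of $v$ to $\C(Y_i)$ is non-trivial, for otherwise $\C(Y_i)$ would embed
equivariantly in the residue field of $v$, on which $\sigma$ acts trivially. So it equals
$l\cdot w$, and $\sigma$ fixes $w$. Let $x_1\in\C(Y_i)$ be a uniformizer of $w$. Since
$\sigma$ multiplies a uniformizer of $v$ by a primitive $e$-th root of unity, up to terms of
higher order, and since $\sigma^{e_i}x_1=x_1$, the number $e$ divides $e_il$.

Choose smooth projective models of the factors such that $w$ is a prime divisor on $Y_i$.
The center of $v$ on the product dominates this divisor. Near the generic point of the center
we can write
$$
\Omega=h\cdot x_1^{N\delta_{\Omega_i}(w)}
\left(\frac{dx_1}{x_1}\wedge dx_2\wedge\ldots\wedge dx_d\right)^{N}
$$
with regular functions $h,x_2,\ldots,x_d$. The form in brackets has at most a simple pole
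along $v$. Therefore $\delta_\Omega(v)\ge l\cdot\delta_{\Omega_i}(w)\ge le_i\ge e$.
\end{proof}

\begin{lem}\label{forms}
Let $\omega=z^{-6}\,dy\wedge dx_1\wedge\ldots\wedge dx_{13}$. The canonical forms $\omega$,
$y\omega$ and $z\omega$ on $Y$ are regular and $A$-invariant. Moreover $\kappa(Y)\le2$.
\end{lem}

\begin{proof}
The invariance holds because $A\subseteq\SL(V)$. Consider the curves
$$
R:\ y_0^9-z_0^7=1\qquad\text{and}\qquad H:\ w^{63}=1-x^2\,.
$$
Letting $\bar w=w_1\cdots w_{13}$, the formulas $y=\bar w^7y_0$, $z=\bar w^9z_0$ define a
generically finite dominant map $R\times H^{13}\to Y$. The pullbacks of $\omega$, $y\omega$,
$z\omega$ are
$$
g\,\frac{dy_0}{z_0^6}\wedge\frac{dx_1}{w_1^{\,j}}\wedge\ldots\wedge
\frac{dx_{13}}{w_{13}^{\,j}}\qquad\text{with}\quad(g,j)=(1,47),\ (y_0,40),\ (z_0,38)\,,
$$
respectively. The form $dy_0/z_0^6$ is regular on the affine curve $R$. At the unique point at
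infinity it has order $46$, while $y_0$ and $z_0$ have orders $-7$ and $-9$. The form $dx/w^j$
on $H$ has order $62-j$ at the points $x=\pm1$, order $2j-64$ at the unique point at infinity,
and no other poles. Hence all three pullbacks are regular, and by \ref{delta} so are the
original forms.

A general fiber $\{f=c\}$ of $(y,z):Y\to\A^2$ is irreducible, and its closure in $(\PP^1)^{13}$
has multidegree $(2,\ldots,2)$. This closure has trivial dualizing sheaf, so the plurigenera of
a desingularization are at most $1$. Now the easy addition formula \cite[Ch.\ 10]{Ii} gives
$\kappa(Y)\le2$.
\end{proof}

\begin{thm}\label{main}
For every $n\ge17$ the variety $X$ of {\em \ref{defX}} is a smooth contractible affine variety
of dimension $n$, and its smooth projective completions have Kodaira dimension $n-12$.
\end{thm}

\begin{proof}
In view of Theorem \ref{contr} we only need to compute $\kappa(X)$. By Lemmas \ref{bir} and
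\ref{forms}
$$
\kappa(X)\le\kappa(Y)+\kappa(C_1)+\kappa(C_2)+\kappa(\tilde S)\le2+1+1+k=n-12\,.
$$
For the converse inequality let $N$ be a multiple of $1260$. We choose regular
$\Gamma$-invariant $N$-canonical forms on the four factors.

On $Y$ we take $\Omega_1=y^{9i}z^{7j}\omega^N$ with $i,j\ge0$ and $9i+7j\le N$. This is a
product of $N$ of the forms in Lemma \ref{forms}, and it is invariant under $\mu_{63}$ since
$63$ divides $N$. These forms are linearly independent, and their number grows like $N^2$.

The covering $C_1/\eps\to\PP^1$ has ramification indices $2,7,3$ over $c_1,c_2,c_3$. Let
$\Omega_2$ be the pullback to $C_1$ of an $N$-canonical form on $\PP^1$ whose only poles are at
these points, of orders at most $N/2$, $6N/7$, $2N/3$. Then $\Omega_2$ is $\Gamma$-invariant and
is already regular on $C_1/\eps$. Such forms span a space of dimension $N/42+1$. In the same
way, the indices $5,3,4$ give a space of dimension $13N/60+1$ of regular invariant forms
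$\Omega_3$ on $C_2$.

Let $D_0$ and $D_\infty$ be the pullbacks to $S$ of the hyperplane $t_1=0$ and of the hyperplane
at infinity. Since $\deg P=2k+8$, the form $dt_1\wedge\ldots\wedge dt_k/\rho$ on $S$ has divisor
$3D_\infty$. For a polynomial $Q\ne0$ of degree $\le N$ the form
$$
\Omega_4=Q(t)\left(\frac{t_1\,dt_1\wedge\ldots\wedge dt_k}{\rho}\right)^N
$$
therefore has divisor $\ge N(D_0+D_\infty)$ on $S$. Its pullback to $\tilde S$ is regular and
$\Gamma$-invariant. These forms span a space of dimension $\binom{N+k}{k}$.

Next we verify condition $(*)$ of Lemma \ref{desc} for an element $\sigma=(g,\iota^\nu,\zeta)\ne1$
of $\Gamma$.

\smallskip

\noindent {\it Case $\zeta\ne1$.} We use the factor $\tilde S$. If $m$ is the order of $\zeta$,
then $\sigma$ acts on $\tilde S$ with order $m$ or $2m$. Let $\sigma$ fix $w$, and let
$l\cdot w'$ be the restriction of $w$ to $\C(S)$. As $m$ is odd, $\sigma^2$ acts on $\tilde S$ as
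an element of order $m$ of the Galois group $\mu_{63}$ of $\C(\tilde S)/\C(S)$. Hence $l\ge m$.
Further $w(\tau)\ne0$, since $\sigma$ multiplies $\tau$ by $\zeta$ and acts trivially on the
residue field. Thus $w'(t_1)\ne0$, and so the center of $w'$ on $S$ lies in $D_0\cup D_\infty$.
This gives $\delta_{\Omega_4}(w')\ge2$, and (\ref{hur}) yields $\delta_{\Omega_4}(w)\ge2m$.

\smallskip

\noindent {\it Case $\zeta=1$, $g\ne1$.} We use the factor $Y$, on which $\sigma$ acts as $g$,
with order $e>1$. Let $\sigma$ fix $w$, and let $\omega'$ be one of $\omega,y\omega,z\omega$. The
form $\omega'$ comes from $Y/\langle g\rangle$, over which $w$ has ramification index $e$. By
(\ref{hur}) the positive integer $\delta_{\omega'}(w)$ is divisible by $e$. As
$\delta_{\Omega_1}(w)$ is an average of such numbers, it is at least $e$.

\smallskip

\noindent {\it Case $\sigma=\iota$.} We use the factor $C_1$, on which $\sigma$ acts as the
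involution $\eps$. Since $\Omega_2$ is regular on $C_1/\eps$, formula (\ref{hur}) gives
$\delta_{\Omega_2}\ge2$ at the fixed points of $\eps$.

\smallskip

By Lemmas \ref{bir} and \ref{desc} all products
$\Omega_1\boxtimes\Omega_2\boxtimes\Omega_3\boxtimes\Omega_4$ descend to regular $N$-canonical
forms on a smooth projective model of $X$. The dimension of their span grows like $N^{2+1+1+k}$.
Hence $\kappa(X)\ge k+4=n-12$.
\end{proof}

\begin{cor}\label{exotic}
For every $n\ge17$ there is a smooth affine variety $X$, diffeomorphic to $\R^{2n}$, which is not
uniruled. In particular $X$ is not rational, stably rational, unirational or rationally connected.
\end{cor}

\begin{proof}
By the Dimca-Ramanujam theorem (see \cite{Za2} or \cite[\S 1.2]{AsOs}) a smooth contractible affine
variety of dimension $n\ge3$ is diffeomorphic to $\R^{2n}$. A uniruled smooth projective variety
has no non-zero pluricanonical forms \cite[Corollary IV.1.11]{Ko}. So the assertion follows from
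Theorem \ref{main}.
\end{proof}

\begin{rems}
1. The orbifold structures with indices $(2,7,3)$ and $(5,3,4)$ on $\PP^1$ account for two of the
$n-12$ dimensions of the pluricanonical image. The twist in Proposition \ref{degen} accounts for
$k$ more, and the surface $Z$ for the remaining two.

2. The twelve missing dimensions are those of the level sets of $f$, which are anticanonical
hypersurfaces in $(\PP^1)^{13}$. Thus none of the varieties constructed here is of general type.
\end{rems}

\end{document}
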